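\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\intr}{\operatorname{int}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}
\title[Contractible Open $n$-Manifolds Split]{Every Contractible Open $n$-Manifold ($n\geq 4$) Has the Double $n$-Space Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sparks constructed uncountably many contractible open $4$-manifolds of the form $U\cup V$ with $U,V,U\cap V\approx\R^4$. We prove that every contractible open $n$-manifold with $n\geq4$ splits in this way, in each of the topological, piecewise linear and smooth categories. In particular, every exotic $\R^4$ is the union of two standard $\R^4$'s, which answers a question on Kirby's problem list. We also use the Casson invariant to show that Mazur's compact contractible $4$-manifolds have no piecewise linear splitting into closed balls.
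\end{abstract}
\maketitle

\section{Introduction}

Most of our arguments take place in the piecewise linear (PL) category, for which we follow \cite{RS}. An \emph{open} manifold is noncompact and has empty boundary. We adopt the terminology of Sparks \cite{Spa}.

\begin{defn}
The notation $A\cup_C B$ stands for a union $A\cup B$ with $A\cap B=C$. An $n$-manifold is an \emph{open splitter}, or has the \emph{double $n$-space property}, if it equals $A\cup_C B$ with $A,B,C\approx\R^n$. It is a \emph{closed splitter} if it equals $A\cup_C B$ with $A,B,C\approx\B^n$.
\end{defn}

Every open splitter is contractible, by the theorems of van Kampen, Mayer--Vietoris and Whitehead. The main result of \cite{Spa} is that there are uncountably many $4$-dimensional open splitters. We show that from dimension four on, contractibility is the only condition.

\begin{thm}\label{main}
Every contractible open $n$-manifold $M$ with $n\geq4$ is the union of two open sets $U$ and $V$ such that $U$, $V$ and $U\cap V$ are homeomorphic to $\R^n$. If $M$ is PL (respectively smooth), all three can be chosen PL homeomorphic (respectively diffeomorphic) to the standard $\R^n$.
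\end{thm}

The dimension bound is sharp, since the statement fails for $n=3$ \cite{GRW}. The smooth case has content even when $M$ is homeomorphic to $\R^4$. Problem 4.43(A) of \cite{Kir} asks whether an exotic $\R^4$ can be the union of two copies of the standard one.

\begin{cor}\label{exotic}
Every exotic $\R^4$ is the union of two open sets which, together with their intersection, are diffeomorphic to the standard $\R^4$.
\end{cor}

Compact $4$-manifolds behave differently. Call a splitting $W=A\cup_C B$ into closed topological balls \emph{overlapping} if $W-A$ and $W-B$ have disjoint closures. Any splitting into PL balls, such as those constructed in \cite{Spa}, can be made overlapping (Lemma \ref{PLoverlap}).

\begin{thm}\label{casson}
If a compact $4$-manifold $W$ has an overlapping splitting into closed balls, then the Casson invariant of $\partial W$ is zero. Consequently, whatever the framing, Mazur's manifold has no overlapping splitting and no PL splitting into closed balls.
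\end{thm}

For these kinds of splitting, this answers Sparks's question of whether Mazur's manifold is a closed splitter. We do not settle that question for wild splittings which fail to overlap.

The subject owes its recent activity to Gabai's splitting of the Whitehead $3$-manifold \cite{Gab11}, and like Gabai we obtain our sets as ascending unions. Our two sides play different roles. The set $V$ is a union of balls. The set $U$ is a union of neighborhoods of $(n-2)$-dimensional polyhedra that collapse to dimension $n-3$. Every subpolyhedron of such a polyhedron also collapses to dimension $n-3$, so the intersection of the two sides stays in the range of engulfing however the balls are placed. Sections \ref{sec:thin} and \ref{sec:enlarge} show that this structure can be kept while we cover $M$ and kill the fundamental group of the intersection. Theorem \ref{main} is proved in Section \ref{sec:proof} and Theorem \ref{casson} in Section \ref{sec:mazur}.

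\section{Background and History}

\subsection{Elementary Results}

Unless we say otherwise, polyhedra are compact, and a \emph{ball} in a PL $n$-manifold is a subpolyhedron PL homeomorphic to an $n$-simplex. We write $X\searrow Y$ if $X$ collapses to $Y$. In this subsection $M$ is a PL $n$-manifold without boundary.

The first lemma is the basic move of engulfing, in which an open set is pushed across one elementary collapse at a time; see \cite{Sta,Rus}.

\begin{lemma}\label{push}
Let $X,Y,Z\subset M$ be polyhedra with $X\searrow Y$ and $X\cap Z\subset Y$. Let $O\supset Y$ and $N\supset\cl(X-Y)$ be open. Then there is a PL homeomorphism $h$ of $M$, equal to the identity on $Y\cup Z$ and outside $N$, with $X\subset h(O)$.
\end{lemma}

\begin{thm}[Stallings \cite{Sta}]\label{stallings}
Let $O\subset M$ be open, with $(M,O)$ $p$-connected and $p\leq n-3$. Let $G$ be a closed, possibly noncompact, subpolyhedron of dimension at most $p$ with $G-O$ compact. Then $G\subset h(O)$ for some compactly supported PL homeomorphism $h$ of $M$.
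\end{thm}

\begin{cor}\label{inball}
Suppose $M$ is contractible and $n\geq4$. Let $B\subset M$ be a ball and $G\subset M$ a polyhedron of dimension at most $n-3$. Any polyhedron that collapses to a subpolyhedron of $B\cup G$ lies in the interior of a ball.
\end{cor}

\begin{proof}
Let $B_1$ be a regular neighborhood of $B$. The spaces $M-B$ and $\intr B_1-B$ are simply connected, and their relative homology vanishes by excision. So Theorem \ref{stallings} applies to $G-B$ in $M-B$, with $O=\intr B_1-B$. Extend the resulting $h$ by the identity on $B$. Then $B\cup G\subset\intr h(B_1)$, and Lemma \ref{push} finishes the proof.
\end{proof}

We recognize Euclidean space by a standard consequence of the PL annulus theorem, as in \cite{Sta}.

\begin{prop}\label{recognize}
If $M$ is nonempty and every compact subset of $M$ lies in a ball, then $M$ is PL homeomorphic to $\R^n$.
\end{prop}

\subsection{History and Recent Work}

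In dimension three, Garity, Repov\v{s} and Wright \cite{GRW} followed Gabai's theorem with uncountably many contractible open manifolds that split and uncountably many that do not.

For $n\geq5$, Osborne and Stern \cite{OS} proved that every contractible open $n$-manifold is the union of two open cells with \emph{contractible} intersection. This is the closest earlier result to Theorem \ref{main} in high dimensions. Ancel and Guilbault \cite{AG} showed that compact contractible $n$-manifolds, $n\geq5$, are closed splitters. Their interiors are therefore open splitters, and so are the Davis manifolds of those dimensions, by work of Ancel, Guilbault and Sparks reported in \cite{Spa}. Ancel \cite{Anc} asked whether all high-dimensional contractible open manifolds split.

In dimension four, Sparks \cite{Spa} built infinitely many closed splitters, the Jester's manifolds, and obtained his open examples as infinite sums of their interiors. His paper also describes the earlier examples of Glaser. Ancel and Sparks \cite{AS} proved that the dunce hat, a spine of Mazur's manifold, is not the union of two collapsible subpolyhedra. They recorded that no contractible open nonsplitter was known in any dimension $n\geq4$, and named the interior of Mazur's manifold as a candidate. Calcut and Du \cite{CD} recently showed that the Mazur and Jester's manifolds obtained by varying the framing are pairwise distinct. They list as open the question of whether any Mazur manifold is a closed splitter.

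In the direction of Kirby's problem, Eli \cite{Eli} recently found infinitely many exotic $\R^4$'s that are unions of two standard copies of $S^1\times\R^3$.

Besides Stallings's engulfing, we borrow from Casson \cite{Cas} the use of finger moves and the idea of killing loops by immersed discs whose own loops are killed at a later stage. Theorem \ref{casson} rests on Lescop's sum formula \cite{Les98}.

\section{Thin Polyhedra}\label{sec:thin}

In this section and the next, $M$ is a contractible open PL $n$-manifold with $n\geq4$, and
\[d=n-2\geq2.\]

\subsection{Collapses}

A \emph{free face} of a union of $d$-simplices in a simplicial complex is a $(d-1)$-simplex lying in exactly one of them. Whether a free face exists does not depend on the triangulation.

\begin{defn}
A polyhedron is \emph{sealed} if it is a nonempty union of $d$-simplices with no free face. A polyhedron is \emph{thin} if it has dimension at most $d$ and contains no sealed subpolyhedron.
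\end{defn}

Clearly \emph{every subpolyhedron of a thin polyhedron is thin}.

\begin{lemma}\label{sheet}
Let $Z$ be a sealed subpolyhedron of a polyhedron $X$. Let $S$ be a connected open subset of $X$ which is a $d$-manifold without boundary. Then $Z$ either contains $S$ or misses $S$.
\end{lemma}

\begin{proof}
Triangulate $X$ with $Z$ as a subcomplex. If the conclusion fails, $S$ meets the interior of a $d$-simplex in $Z$ and the interior of a $d$-simplex not in $Z$. Join them by a path in $S$ that misses the $(d-2)$-skeleton. The path leaves $Z$ through a free face, a contradiction.
\end{proof}

In particular, if $\dim X\leq d$, then $Z$ is a subcomplex of every triangulation of $X$.

\begin{lemma}\label{thincollapse}
A polyhedron $P$ of dimension at most $d$ is thin if and only if it collapses to a polyhedron of dimension at most $d-1=n-3$.
\end{lemma}

\begin{proof}
Collapse $d$-simplices from free faces for as long as possible. If any remain, their union is sealed. Conversely, suppose $P$ collapses to dimension at most $d-1$, and triangulate so that the collapse is simplicial. A sealed $Z\subset P$ would be a subcomplex, and the first $d$-simplex of $Z$ to be removed would exhibit a free face of $Z$.
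\end{proof}

We need two ways of producing thin polyhedra.

\begin{lemma}\label{cone}
Every nonempty thin polyhedron $P\subset M$ lies in a thin polyhedron $P_1\subset M$ such that the inclusion $P\to P_1$ is null-homotopic.
\end{lemma}

\begin{proof}
Let $P\searrow G$ with $\dim G\leq d-1$, and form an abstract polyhedron $X$ by attaching to $P$ the cone on $G$. Then $X$ is collapsible and $\dim X\leq d$, so $X$ is thin. Since $M$ is contractible, the inclusion of $P$ extends to a map $f:X\to M$. By general position \cite[Ch.~5]{RS} we may take $f$ to be PL and nondegenerate, with singular set of dimension at most $2d-n=d-2$.

Put $P_1=f(X)$, and triangulate so that $f:X\to P_1$ is simplicial. Then $f$ induces bijections on the sets of $d$-simplices and of $(d-1)$-simplices. A sealed subcomplex of $P_1$ would therefore give one in $X$, so $P_1$ is thin. The inclusion $P\to P_1$ factors through the contractible space $X$.
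\end{proof}

\begin{lemma}\label{replace}
Let $P\subset M$ be thin and triangulated. Let $H\subset M$ be a polyhedron such that $P\cap H$ is a finite disjoint union of $d$-discs, each in the interior of a $d$-simplex of $P$. If $R\subset H$ is thin, then so is
\[P'=\cl(P-H)\cup R.\]
\end{lemma}

\begin{proof}
Suppose $Z\subset P'$ is sealed. For each $d$-simplex $\sigma$ of $P$, the set $\intr\sigma-H$ is open in $P'$, and it is connected because $d\geq2$. By Lemma \ref{sheet}, $Z$ contains it or misses it. Let $Z_0$ be the union of those $\sigma$ for which $Z$ contains it.

If $Z_0$ is nonempty, it has a free face $\tau$, since $P$ is thin. As $\tau$ misses $H$, the polyhedra $Z$ and $Z_0$ agree near an interior point of $\tau$. Then $Z$ has a free face, which is impossible. So $Z_0$ is empty, and $Z$ lies in the union of $R$ and a polyhedron of dimension less than $d$. Being a union of $d$-simplices, $Z$ lies in $R$. This contradicts the thinness of $R$.
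\end{proof}

\subsection{Thin Pairs}

The finite stages of our splitting have the following form.

\begin{defn}
A pair $(E,F)$ of polyhedra in $M$ is a \emph{thin pair} if $F$ lies in a ball and there is a thin polyhedron $P\subset E$, called a \emph{core}, such that
\[E\searrow P\cup(E\cap F)\qquad\text{and}\qquad E\cap F\searrow P\cap F.\]
\end{defn}

The second collapse gives $P\cup(E\cap F)\searrow P$, and so $E\searrow P$. Both $P$ and $P\cap F$ are thin. Hence \emph{both $E$ and $E\cap F$ collapse to dimension at most $n-3$}.

If $P$ is thin and $F$ is any ball, then $(P,F)$ is a thin pair with core $P$. So is $(N,F)$, where $N$ is the second derived neighborhood of $P$ in a triangulation of $M$ having $P$ and $F$ as subcomplexes. Indeed, the usual collapse $N\searrow P$ treats the first derived simplices $\sigma$ that meet $P$ but do not lie in it, in order of decreasing dimension, collapsing $N\cap\sigma$ to $N\cap\partial\sigma$. Treating first those $\sigma$ not in $F$, and then those in $F$, gives the two required collapses.

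\begin{lemma}\label{recover}
Let $(E,F)$ be a thin pair with core $P$, and let $K$ be a compact neighborhood of $E$. Let $O\supset P$ and $O'\supset F$ be open. Then there is a PL homeomorphism $h$ of $M$, equal to the identity on $P$ and outside $K$, with $E\subset h(O)$ and $F\subset h(O')$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{push} to $P\cup(E\cap F)\searrow P$. This gives $h_1$, fixed on $P$ and outside $O'\cap\intr K$, with $P\cup(E\cap F)\subset h_1(O)$. Note that $h_1(O')=O'$.

Apply the lemma again to $E\searrow P\cup(E\cap F)$, with $Z=F$. This gives $h_2$, fixed on $P\cup F$ and outside $K$, with $E\subset h_2h_1(O)$. Since $F=h_2(F)\subset h_2h_1(O')$, we may take $h=h_2h_1$.
\end{proof}

The next proposition says that to enlarge a thin pair it suffices to enlarge its core and its second member.

\begin{prop}\label{transfer}
Let $(E,F)$ be a thin pair with core $P$, and let $K$ be a compact neighborhood of $E$. Let $(E_1,F_1)$ be a thin pair with $P\subset E_1$ and $F\subset F_1$. Then there are a thin pair $(E',F')$, with $F'$ a ball, and a PL homeomorphism $h$ of $M$, equal to the identity on $P$ and outside $K$, such that
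\[E\cup h(E_1)\subset\intr E'\qquad\text{and}\qquad F\cup h(F_1)\subset\intr F'.\]
\end{prop}

\begin{proof}
Choose a ball $B_0$ with $F_1\subset\intr B_0$. As above, choose a derived neighborhood $A_0$ of a core of $(E_1,F_1)$ so that $(A_0,B_0)$ is a thin pair. By Lemma \ref{recover}, applied to $(E_1,F_1)$, some PL homeomorphism of $M$ carries $(A_0,B_0)$ to a thin pair $(A,B)$ with $E_1\subset\intr A$ and $F_1\subset\intr B$. Now apply Lemma \ref{recover} to $(E,F)$, with $O=\intr A$ and $O'=\intr B$, to obtain $h$. Put $(E',F')=(h(A),h(B))$.
\end{proof}

\section{Handles and Fingers}\label{sec:enlarge}

\subsection{Covering a Compact Set}

We start with a familiar use of the dual skeleton; compare \cite[\S2]{Tay} in dimension four.

\begin{lemma}\label{handlebody}
Every compact set $K\subset M$ lies in the interior of a regular neighborhood of a polyhedron of dimension at most $d$.
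\end{lemma}

\begin{proof}
Since $H^1_c(M)\cong H_{n-1}(M)=0$, the manifold $M$ has one end. We may therefore enlarge $K$ so that $M-K$ is connected, and then $(M,M-K)$ is $1$-connected. Triangulate $M$, and let $G$ be the dual $1$-skeleton. By Theorem \ref{stallings}, after moving the triangulation by a PL homeomorphism we have $G\cap K=\emptyset$.

Each simplex of the barycentric subdivision is the join of a simplex in the $d$-skeleton and a simplex in $G$. Choosing the next derived subdivision with its new vertices close to $G$, we place $K$ in the interior of a derived neighborhood of the $d$-skeleton. As $K$ is compact, a finite subcomplex of the $d$-skeleton suffices.
\end{proof}

\begin{prop}\label{cover}
Let $P\subset M$ be thin, $B\subset M$ a ball and $K\subset M$ compact. Then there is a thin pair $(E,F)$ with $P\subset E$, $B\subset F$ and $K\subset E\cup F$.
\end{prop}

\begin{proof}
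By Lemma \ref{handlebody}, $K\cup P\cup B$ lies in the interior of a compact $n$-manifold $Q$ having a handle decomposition with handles of index at most $d$. Write $Q=F\cup H$, where $F$ is the union of the handles of index less than $d$, and $H$ is the disjoint union of the $d$-handles $H_j=\B^d\times\B^2$. Then $H_j\cap F=\partial\B^d\times\B^2$.

We adjust this decomposition by isotopies of $Q$. By the disc theorem we may assume $B\subset\intr F$. Triangulate $P$. The cocores $\{0\}\times\B^2$ have dimension $n-d$, so after a small move they meet $P$ transversely in finitely many points, all interior to $d$-simplices. Shrinking the $d$-handles towards their cocores, we arrange that
\[P\cap H_j=\B^d\times\Phi_j\]
for finite sets $\Phi_j\subset\intr\B^2$, with each of these discs interior to a $d$-simplex of $P$. We still have $B\subset F$. Since $F$ collapses to dimension at most $n-3$, it lies in a ball by Corollary \ref{inball}.

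Put $E=P\cup H$, so that $E\cup F=Q\supset K$. It remains to find a core. Choose a PL arc $T_j\subset\intr\B^2$ containing $\Phi_j$ and a point $y_j\in T_j$. Define
\[R_j=(\partial\B^d\times T_j)\cup(\B^d\times\{y_j\})\subset H_j.\]
Each $R_j$ is $d$-dimensional and collapsible, hence thin. Since $\cl(P-H)=P\cap F$, Lemma \ref{replace} shows that
\[P'=(P\cap F)\cup\bigcup_jR_j\]
is thin. The collapses
\[H_j\searrow(\partial\B^d\times\B^2)\cup(\B^d\times\{y_j\})\]
give $E\searrow P'\cup(E\cap F)$. The collapses $\partial\B^d\times\B^2\searrow\partial\B^d\times T_j$ remove no point of $P\cap F$, because $\Phi_j\subset T_j$. They therefore give $E\cap F\searrow P'\cap F$. So $P'$ is a core.
\end{proof}

\subsection{Finger Moves}

In this subsection $n=4$. Here a $2$-complex need not lie in a ball, and we compensate with finger moves.

A \emph{finger move} on a surface pushes a small disc along an arc and through another small disc, creating two double points. It is supported in a ball about the arc. We take this ball to be $H=[-2,2]^4$, with coordinates $(x,y,s,t)$, meeting the surface in the discs
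\[D_+=\{y=0,\ t=0\}\qquad\text{and}\qquad D_-=\{y=1,\ s=0\}.\]
The move replaces $D_-$ by the disc
\[D_*=\{s=0,\ y=\max(|x|,|t|)-1\},\]
which has the same boundary. The two points of $D_*\cap D_+$ are paired by the Whitney disc $\Omega=\{s=t=0,\ |x|-1\leq y\leq0\}$.

\begin{lemma}\label{model}
The polyhedron $R=D_+\cup D_*\cup\Omega$ is thin, and $H\searrow R$.
\end{lemma}

\begin{proof}
Each of $D_+$ and $D_*$ meets the rest of $R$ in an arc of $\partial\Omega$ and collapses to that arc. So $R\searrow\Omega$, and $R$ is collapsible and hence thin.

Collapsing in the $s$-direction takes $H$ to $\{s=0\}\cup D_+$. Collapsing the cube $\{s=0\}$ in the $y$-direction towards $D_*$ then leaves $D_+\cup D_*\cup\{s=t=0\}$. The square $\{s=t=0\}$ is cut by $D_+\cup D_*$ into $\Omega$ and four other discs. Each of the four has a free edge on the boundary of the square, and collapsing them leaves $R$.
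\end{proof}

By a \emph{generic immersion} we mean a proper, locally flat immersion whose only singularities are transverse interior double points. We use the following standard description of homotopies between surfaces.

\begin{thm}\label{fingers}
Let $f_0,f_1:S\to X$ be generic immersions of a compact orientable surface in an orientable $4$-manifold. Suppose they agree near $\partial S$ and are homotopic rel $\partial S$. After adding finitely many local kinks to $f_1$, one can perform finger moves on $f_0$ and on $f_1$, in each case along finitely many disjoint arcs in $\intr X$, so that the results are ambient isotopic rel $\partial X$.
\end{thm}

The kinks are chosen to equalize the relative normal Euler numbers on each component, and the immersions are then regularly homotopic \cite{Hir}, \cite[Ch.~1]{FQ}. A generic regular homotopy consists of isotopies, finger moves and their inverses, the Whitney moves. Since arcs can be moved off Whitney discs, the finger moves can be done first and simultaneously. See \cite[\S1.6]{FQ}, \cite[Prop.~4.3 and Rem.~4.4]{Gab20} and \cite[Thm.~6.5.1]{BPT}. The theorem is usually stated smoothly. It applies equally in the PL category, because a PL $4$-manifold can be smoothed together with its locally flat surfaces, which have normal disc bundles \cite{Wal}.

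\begin{cor}\label{fingerball}
Let $B\subset M^4$ be a ball, and let $S$ be a compact orientable locally flat surface properly embedded in $X=M-\intr B$. There are finger moves, supported in disjoint balls in $M-B$, that change $S$ to an immersed surface $S^*$ such that $B\cup S^*$ lies in a ball.
\end{cor}

\begin{proof}
By van Kampen's theorem and excision, $\partial B\to X$ is a homotopy equivalence. So the inclusion $f_0$ of $S$ is homotopic, rel a neighborhood of $\partial S$, to a generic immersion $f_1$ into a collar of $\partial B$ in $X$. Apply Theorem \ref{fingers}, adding the kinks inside the collar, and let $S^*$ be the result of the finger moves on $f_0$.

The union of $B$ and the collar is a ball. By Corollary \ref{inball}, this ball and the arcs guiding the finger moves on $f_1$ lie in the interior of a ball $B'$. Taking those fingers narrow, we keep the resulting surface in $B'$. The ambient isotopy that carries this surface to $S^*$ extends over $B$ by the identity. It carries $B'$ to a ball containing $B\cup S^*$.
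\end{proof}

\subsection{Killing Loops in the Intersection}

We return to arbitrary $n\geq4$. Call an inclusion $X\subset Y$ \emph{$1$-trivial} if every map of a finite graph, connected or not, into $X$ is homotopic in $Y$ to a constant map.

\begin{prop}\label{kill}
Let $P\subset M$ be thin and nonempty, and let $B\subset M$ be a ball. Then there is a thin pair $(E,F)$ with $P\subset E$ and $B\subset F$ such that $P\cap B\subset E\cap F$ is $1$-trivial.
\end{prop}

\begin{proof}
Take $P_1\supset P$ as in Lemma \ref{cone}, and triangulate $M$ with $P$, $P_1$ and $B$ as subcomplexes.

Suppose $n\geq5$. By Corollary \ref{inball}, some ball $F$ contains $B$ and the $2$-skeleton of $P_1$. By cellular approximation, the $1$-skeleton of $P\cap B$ is null-homotopic in that $2$-skeleton. So $(P_1,F)$ is the required pair.

Suppose now that $n=4$. By Corollary \ref{inball}, some ball contains $B$ and the $1$-skeleton of $P_1$. Let $B_1$ be a second derived neighborhood of that ball, in a subdivision having the ball and $P_1$ as subcomplexes. Then $B_1$ is a ball, and $S=P_1-\intr B_1$ is a compact planar surface lying in the interiors of the original $2$-simplices of $P_1$. It is locally flat and properly embedded in $M-\intr B_1$.

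Apply Corollary \ref{fingerball} to $B_1$ and $S$. Let $H\subset M-B_1$ be the union of the balls supporting the finger moves, and let $P^*$ be the polyhedron into which these moves change $P_1$. There is a ball $B_2\supset B_1\cup P^*$. There is also a map $P_1\to P^*$ which is the identity outside $H$, and in particular on $P\cap B$. Hence
\begin{equation}\label{null}
P\cap B\ \text{ is null-homotopic in }P^*.
\end{equation}

The polyhedron $P^*$ need not contain $P$. We recover $P$ by adding the Whitney discs. Let $R\subset H$ be the union of the polyhedra of Lemma \ref{model}, one in each ball, and put
\[P'=\cl(P_1-H)\cup R\supset P^*.\]
By Lemma \ref{replace}, $P'$ is thin. The set $H\cap\cl(P_1-H)$ consists of the circles $\partial D_\pm$, which lie in $R$. So $H\searrow R$ gives $P_1\cup H\searrow P'$. Also $(P_1\cup H)\cap B_1=P'\cap B_1$, since $H$ misses $B_1$. Thus $(P_1\cup H,B_1)$ is a thin pair with core $P'$.

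Apply Proposition \ref{transfer} to this pair, with $(E_1,F_1)=(P',B_2)$. We obtain a thin pair $(E,F)$ and a homeomorphism $h$ fixing $P'$, with $P_1\cup H\subset E$ and $B_1\cup h(B_2)\subset F$. In particular $P\subset E$ and $B\subset F$. Moreover $P^*\subset E$ and $P^*=h(P^*)\subset h(B_2)\subset F$. The proposition now follows from \eqref{null}.
\end{proof}

\section{Contractible Open Manifolds Split}\label{sec:proof}

We collect the preceding results into one inductive step.

\begin{prop}\label{step}
Let $M$ be a contractible open PL $n$-manifold with $n\geq4$, and let $K\subset M$ be compact. Let $(E,F)$ be a thin pair with $E$ nonempty and $F$ a ball. Then there is a thin pair $(E',F')$, with $F'$ a ball, $E\subset\intr E'$ and $F\subset\intr F'$, such that
\begin{enumerate}
\item[(a)] the inclusion $E\to E'$ is null-homotopic;
\item[(b)] $K\subset E'\cup F'$;
\item[(c)] $E\cap F\subset E'\cap F'$ is $1$-trivial.
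\end{enumerate}
\end{prop}

\begin{proof}
In a succession of enlargements, each of (a), (b) and (c) holds for the composite if it holds at one step. So it suffices to achieve them one at a time. Enlarge $K$ to a compact neighborhood of $E$, and let $P$ be a core of $(E,F)$. In each case we choose a thin pair $(E_1,F_1)$ with $P\subset E_1$ and $F\subset F_1$, and take $(E',F')$ and $h$ from Proposition \ref{transfer}.

For (a), take $(E_1,F_1)=(P_1,F)$ with $P_1$ as in Lemma \ref{cone}. Since $h$ fixes $P$, the polyhedron $P$ is null-homotopic in $h(P_1)\subset E'$. Now use $E\searrow P$.

For (b), take the pair given by Proposition \ref{cover}. Since $h$ is the identity outside $K$,
\[K=h(K)\subset h(E_1)\cup h(F_1)\subset E'\cup F'.\]

For (c), take the pair given by Proposition \ref{kill}. Since $h$ fixes $P\cap F$, the inclusion of $P\cap F$ in $h(E_1\cap F_1)\subset E'\cap F'$ is $1$-trivial. Now use $E\cap F\searrow P\cap F$.
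\end{proof}

We can now prove our main result.

\medskip
\noindent\textbf{Theorem \ref{main}.} \emph{Every contractible open $n$-manifold $M$ with $n\geq4$ splits as $\R^n\cup_{\R^n}\R^n$, in each of the topological, PL and smooth categories.}

\begin{proof}
First let $M$ be PL. Choose compact sets $K_1,K_2,\dots$ covering $M$. Let $F_0$ be a ball and $E_0$ a point of $F_0$. Proposition \ref{step}, used with $K=K_i$ at the $i$th step, gives thin pairs $(E_i,F_i)$. Put
\[U=\bigcup_iE_i,\qquad V=\bigcup_iF_i.\]
These sets are open, and $U\cup V=M$ by (b). Every compact subset of $U$, of $V$, or of $U\cap V$ lies in some $E_i$, $F_i$, or $E_i\cap F_i$, respectively.

By Proposition \ref{recognize}, $V$ is PL homeomorphic to $\R^n$. By (a), $U$ is contractible. By (c), the nonempty set $U\cap V$ is connected and simply connected. Since $U$, $V$ and $M$ are contractible, the Mayer--Vietoris sequence shows that $U\cap V$ is acyclic. So $U\cap V$ is contractible too.

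Each $E_i$ and each $E_i\cap F_i$ collapses to dimension at most $n-3$. Apply Corollary \ref{inball} inside the contractible manifolds $U$ and $U\cap V$. It shows that $E_i$ lies in a ball in $U$, and that $E_i\cap F_i$ lies in a ball in $U\cap V$. By Proposition \ref{recognize}, both manifolds are PL homeomorphic to $\R^n$.

If $M$ is smooth, apply the PL case to a Whitehead triangulation. Open subsets of $M$ inherit compatible smooth and PL structures. A smooth manifold whose compatible PL structure is that of $\R^n$ is diffeomorphic to the standard $\R^n$, by a theorem of Munkres \cite{Mun} which holds in all dimensions.

Finally, a contractible open topological $n$-manifold has a PL structure. For $n\geq5$ the only obstruction lies in $H^4(M;\Z/2)=0$ \cite{KS}. For $n=4$, every connected noncompact manifold is smoothable \cite[\S8.2]{FQ}. So the topological case follows from the PL case.
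\end{proof}

Corollary \ref{exotic} is a special case of the smooth statement.

\section{Closed Splitters and the Mazur Manifolds}\label{sec:mazur}

A $4$-dimensional closed splitter is contractible, so its boundary is an integral homology sphere. We write $\lambda$ for the Casson invariant \cite{AM}. In this section $\partial$ and $\intr$ always denote manifold boundary and manifold interior, and coefficients are integers.

\subsection{Overlapping Splittings}

The following is a small variation on Sparks's method of splitting a manifold by splitting its spine \cite{Spa}.

\begin{lemma}\label{PLoverlap}
Let $W$ be a compact PL $4$-manifold. Suppose that $W$, or a spine of $W$, is a union of subpolyhedra $X_1$ and $X_2$ with $X_1$, $X_2$ and $X_1\cap X_2$ collapsible. Then $W$ has an overlapping splitting. This applies in particular if $W$ splits into PL balls.
\end{lemma}

\begin{proof}
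Triangulate $W$ with $X_1$ and $X_2$ as subcomplexes, and let $N(\,\cdot\,)$ denote the second derived neighborhood. Then $N(X_1)$, $N(X_2)$ and $N(X_1)\cap N(X_2)=N(X_1\cap X_2)$ are regular neighborhoods of collapsible polyhedra, hence PL balls. If $X_1\cup X_2=W$, this splitting is overlapping. If $X_1\cup X_2$ is a spine, we have split $N(X_1\cup X_2)\approx W$ into PL balls, and the first case applies.
\end{proof}

\subsection{A Theorem of Lescop}

A \emph{homology handlebody} is a compact oriented $3$-manifold $Y$ with the homology of a handlebody. Its \emph{Lagrangian} is the kernel of $H_1(\partial Y)\to H_1(Y)$.

\begin{thm}[Lescop \cite{Les98}; see also \cite{Les04}]\label{lescop}
Let $Y_0$ and $Z_0$ be disjoint homology handlebodies in a homology sphere. Let $Y_1$ and $Z_1$ be homology handlebodies with the same boundaries and Lagrangians as $Y_0$ and $Z_0$, respectively. Let $\Sigma_{ij}$ be the result of replacing $Y_0$ by $Y_i$ and $Z_0$ by $Z_j$. Then
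\begin{equation}\label{alt}
\lambda(\Sigma_{00})-\lambda(\Sigma_{10})-\lambda(\Sigma_{01})+\lambda(\Sigma_{11})
\end{equation}
is a universal multiple of the contraction, by linking numbers, of the triple intersection forms of the closed manifolds $Y_0\cup-Y_1$ and $Z_0\cup-Z_1$. In particular, \eqref{alt} vanishes if the triple cup product on $H^1(Y_0\cup-Y_1)$ is zero.
\end{thm}

The pieces that arise from a splitting may be disconnected, so we need an extension of the last statement.

\begin{defn}
Let $Y_0$ and $Y_1$ be compact oriented $3$-manifolds with the same oriented boundary $F$. They are \emph{matched} if there are a finite disjoint union $\T$ of tori $(S^1)^k$, $k\geq0$, and maps $\varphi_i:Y_i\to\T$ such that
\begin{enumerate}
\item $\varphi_0$ and $\varphi_1$ agree on $F$;
\item each $\varphi_i$ induces isomorphisms on $H_0$ and $H_1$;
\item $\varphi_0\cup\varphi_1$ sends the fundamental class of $Y_0\cup_F-Y_1$ to zero in $H_3(\T)$.
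\end{enumerate}
\end{defn}

\begin{prop}\label{fourterm}
Let $Y_0,Y_1$ be matched, with boundary $F\neq\emptyset$, and let $Z_0,Z_1$ be matched, with boundary $-F$. If all four manifolds $\Sigma_{ij}=Y_i\cup_FZ_j$ are homology spheres, then \eqref{alt} vanishes.
\end{prop}

\begin{proof}
We use induction on the number of components of $F$.

If $F$ is connected, then all four pieces are homology handlebodies, by Alexander duality. Both $Y_i$ have Lagrangian $\ker(H_1(F)\to H_1(\T))$, and in the same way the $Z_j$ have a common Lagrangian. The maps $H_1(F)\to H_1(Y_i)$ are onto, so the Mayer--Vietoris sequence shows that $Y_0\cup-Y_1\to\T$ is an isomorphism on $H_1$. Thus every class in $H^1(Y_0\cup-Y_1)$ is pulled back from $\T$, and triple cup products vanish by (3). After inserting a collar of $F$ between the pieces, we apply Theorem \ref{lescop}.

Suppose $F$ is disconnected. Form the graph whose vertices are the components of $Y_0$ and $Z_0$ and whose edges are the components of $F$. It is a tree, because $\Sigma_{00}$ is a homology sphere, and it has at least two edges. So, after interchanging $Y$ and $Z$ if necessary, there are components $F'\neq F''$ of $F$ lying in one component of $Z_0$ and in different components of $Y_0$. By (1) and (2), the same holds for $Z_1$ and $Y_1$.

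Let $\psi_0,\psi_1$ be the maps matching $Z_0$ and $Z_1$. Choose a properly embedded arc $\alpha_0\subset Z_0$ from $F'$ to $F''$. On each component, $\psi_1$ is surjective on fundamental groups. So there is a properly embedded arc $\alpha_1\subset Z_1$, with the same endpoints, such that $\psi_1\alpha_1\simeq\psi_0\alpha_0$ rel endpoints. Choose tubes $N_j\approx\B^2\times I$ about the $\alpha_j$ with the same end discs. Identify $N_0$ with $N_1$ by an orientation preserving homeomorphism that is the identity on those discs. After a homotopy rel $F$, the maps $\psi_j$ agree on the identified tube $N$.

Now transfer the tube to the other side, putting
\[Z_j'=\cl(Z_j-N),\qquad Y_i'=Y_i\cup N.\]
The manifolds $\Sigma_{ij}$ are unchanged, and the common boundary has one component fewer. It remains to check that the new pieces are matched.

The manifold $Z_j$ is obtained from $Z_j'$ by attaching a $2$-handle along a meridian of $N$. This curve bounds $F'$ minus a disc, so $Z_j'\to Z_j$ is an isomorphism on $H_0$ and $H_1$. Thus the restrictions of the $\psi_j$ satisfy (1) and (2). They satisfy (3) because the two copies of $N$ make cancelling contributions to the image of the fundamental class.

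The manifold $Y_i'$ is obtained by joining two components of $Y_i$ with a $1$-handle. Replace the two corresponding tori by their product, including each as a factor, and extend both $\varphi_i$ over $N$ by the same map. Then (1) and (2) hold, and (3) holds because the two copies of $N$ again cancel.
\end{proof}

\subsection{The Casson Invariant of a Splitter}

\begin{prop}\label{vanish}
If $W^4=A\cup_CB$ is an overlapping splitting into closed balls, then $\lambda(\partial W)=0$.
\end{prop}

\begin{proof}
Orient $W$, and give $A$, $B$, $C$ and all four boundaries the induced orientations. Choose a continuous $u:W\to[0,1]$ equal to $0$ on $\cl(W-B)$ and to $1$ on $\cl(W-A)$. On the open set $\{u<1\}$ we have $A=W$ and $C=B$, and hence $\partial A=\partial W$ and $\partial C=\partial B$. On $\{u>0\}$ we have $B=W$ and $C=A$, and hence $\partial B=\partial W$ and $\partial C=\partial A$.

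After perturbing $u$, we may assume that $u|\partial W$ is smooth near the level $1/2$ and has $1/2$ as a regular value. The closed surface $F=\partial W\cap\{u=1/2\}$ is then bicollared in all four boundaries. It is the common boundary of the compact $3$-manifolds
\begin{align*}
Y_0&=\partial C\cap\{u\leq1/2\},& Z_0&=\partial C\cap\{u\geq1/2\},\\
Y_1&=\partial W\cap\{u\leq1/2\},& Z_1&=\partial W\cap\{u\geq1/2\},
\end{align*}
and we have
\begin{equation}\label{four}
Y_0\cup Z_0=\partial C,\quad Y_1\cup Z_0=\partial A,\quad Y_0\cup Z_1=\partial B,\quad Y_1\cup Z_1=\partial W.
\end{equation}
If $F$ is empty, then the connected manifold $\partial W$ lies in $\partial A$ or $\partial B$, so it is $S^3$ and we are done. Assume $F\neq\emptyset$. Then none of the four pieces has a closed component.

We claim that $Y_0$ and $Y_1$ are matched. By invariance of domain, $\intr C$ is an open subset of $\intr A$. The compact set
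\[T=(A-\intr C)\cap\{u\leq1/2\}\]
contains $Y_0$ and $Y_1$. Since $A$ and $C$ agree on $\{u>0\}$,
\[T-Y_0=A-C,\qquad T-Y_1=\intr A-\intr C.\]
We use \v{C}ech cohomology, as $T$ may be wild. First,
\[\check H^*(T,Y_0)\cong\check H_c^*(A-C)\cong\check H^*(A,C)=0.\]
Second, $\intr C\subset\intr A$ is an open inclusion of one copy of $\R^4$ in another, so it induces an isomorphism on compactly supported cohomology. Hence
\[\check H^*(T,Y_1)\cong\check H_c^*(\intr A-\intr C)=0.\]
So both restrictions $\check H^*(T)\to H^*(Y_i)$ are isomorphisms.

In particular, $T$ has finitely many components, each containing exactly one component of each $Y_i$. On each component of $T$, represent a basis of $\check H^1$ by maps to $S^1$. Together these give a map from $T$ to a disjoint union of tori $\T$. Its restrictions $\varphi_i$ to the $Y_i$ agree on $F$ and are isomorphisms on $H_0$ and $H^1$. They are isomorphisms on $H_1$ as well, since $Y_i$ lies in a $3$-sphere and so has torsion-free first homology. The map $Y_0\cup_F-Y_1\to\T$ factors through $T$, and $\check H^3(T)\cong H^3(Y_0)=0$. So this map is zero on $H^3$. As $H_3(\T)$ is free, it sends the fundamental class to zero. This proves the claim.

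The same argument with $B$ in place of $A$ shows that $Z_0$ and $Z_1$ are matched. The first three manifolds in \eqref{four} are $3$-spheres, so Proposition \ref{fourterm} gives $\lambda(\partial W)=0$.
\end{proof}

\subsection{The Mazur Manifolds}

Let $\Gamma\subset S^1\times S^2$ be Mazur's curve \cite{Maz}. For $k\in\Z$, let $M\!a_k$ be obtained from $S^1\times\B^3$ by attaching a $2$-handle along $\Gamma$, with framing differing from Mazur's by $k$ twists.

\begin{proof}[Proof of Theorem \ref{casson}]
By Proposition \ref{vanish} and Lemma \ref{PLoverlap}, it remains to check that $\lambda(\partial M\!a_k)\neq0$.

Akbulut and Kirby \cite{AK} identified $\partial M\!a_0$, up to orientation, with the Brieskorn sphere $\Sigma(2,5,7)$. The Casson invariant of a Brieskorn homology sphere is one eighth of the signature of its Milnor fiber \cite{FS}. Here that signature is $-16$, so $\lambda(\partial M\!a_0)=\pm2$.

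Let $\kappa\subset\partial M\!a_0$ be the belt circle of the $2$-handle. Its exterior is the exterior of $\Gamma$. Filling along the meridian of $\Gamma$ gives $S^1\times S^2$, so this filling is $0$-surgery on $\kappa$, and $\kappa$ has Alexander polynomial $\Delta_\kappa=1$. The manifold $\partial M\!a_k$ is $\pm1/k$-surgery on $\kappa$. Casson's surgery formula \cite{AM} now gives
\[\lambda(\partial M\!a_k)=\lambda(\partial M\!a_0)\pm\frac k2\,\Delta_\kappa''(1)=\pm2.\qedhere\]
\end{proof}

Combining our two theorems with Lemma \ref{PLoverlap}, we obtain the following.

\begin{cor}
For every $k$, the interior of $M\!a_k$ splits smoothly as $\R^4\cup_{\R^4}\R^4$. However, no spine of $M\!a_k$ is the union of two collapsible subpolyhedra with collapsible intersection.
\end{cor}

The overlapping hypothesis was used to find the surface $F$. What remains of Sparks's question is the following.

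\begin{ques}
Does some $M\!a_k$ have a splitting into closed topological balls that is not overlapping?
\end{ques}

\end{document}
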